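# On Unique Continuation at the Boundary for the Polyharmonic, Lamé and Stokes Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** From an integral identity with two power weights we derive doubling estimates at the boundary for polyharmonic functions, and for solutions of the Lamé and Stokes systems, with zero Dirichlet data. In every dimension they give strong unique continuation at each boundary point of a $C^{1,\alpha}$ domain. On $C^1$ domains they show that the traction of a nontrivial solution of either system cannot vanish on a set of positive surface measure.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded Lipschitz domain with outward unit normal $N$, and let $B$ be a ball centered on $\partial\Omega$. We study solutions of

$$\Delta^m u=0\ \text{ in } B\cap\Omega,\qquad u=\nabla u=\dots=\nabla^{m-1}u=0\ \text{ on } B\cap\partial\Omega, \tag{1.1}$$

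and of

$$\Delta u=\nabla p,\quad \operatorname{div}u+\kappa p=0\ \text{ in } B\cap\Omega,\qquad u=0\ \text{ on } B\cap\partial\Omega. \tag{1.2}$$

Here $\kappa\ge0$ is a constant. For $\kappa=0$, (1.2) is the Stokes system, and for $\kappa=\mu/(\lambda+\mu)>0$ it is the Lamé system. For (1.2) we put $m=1$. A *solution in $B$* is a function $u\in W^{m,2}(B)$ that vanishes in $B\setminus\Omega$ and satisfies the equation in $B\cap\Omega$. It is *nontrivial* if it does not vanish identically on any component of $B\cap\Omega$.

Two questions arise. Can a nontrivial solution vanish to infinite order at a point of $B\cap\partial\Omega$? Can its remaining Cauchy data vanish on a set of positive measure?

For harmonic functions both answers are negative on $C^{1,1}$ domains (Lin [Li]), on convex domains (Adolfsson, Escauriaza and Kenig [AEK]) and on Dini domains [AE, KN]. Tolsa [T] answered the second question on $C^1$ domains and on Lipschitz domains with small constant. These proofs use Almgren's frequency function, for which no substitute is available for (1.2), or for (1.1) with $m\ge2$.

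For the clamped plate in the plane, strong unique continuation at the boundary was proved by Alessandrini, Rosset and Vessella [ARV], and a doubling inequality by Morassi, Rosset and Vessella [MRV]. They allow variable isotropic coefficients, but require a $C^{6,\alpha}$ boundary, which they flatten by a conformal map. Le Rousseau and Robbiano [LR] proved boundary Carleman estimates with smooth weights for the clamped bilaplacian on smooth domains. To our knowledge, for $n\ge3$ the first question has remained open for the biharmonic, Lamé and Stokes equations, even on $C^\infty$ domains. It is of particular interest in inverse problems. Boundary doubling leads to the optimal logarithmic stability for an unknown boundary in the scalar case [ABRV], while the estimate in [MR] for a rigid inclusion in an elastic body is of log-log type.

For $Q\in\partial\Omega$, write $T(Q,r)=B(Q,r)\cap\Omega$, $I(Q,r)=B(Q,r)\cap\partial\Omega$ and

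$$h(Q,r)=\|u\|_{L^2(T(Q,r))},\qquad D(Q,r)=\log_2\frac{h(Q,2r)}{h(Q,r)}. \tag{1.3}$$

By interior analyticity, $h>0$ for nontrivial solutions. We say that $u$ vanishes to infinite order at $Q$ if $h(Q,r)=O(r^K)$ for every $K$. The following theorem takes the place of the monotonicity of the frequency.

**Theorem 1.4.** *For each $\varepsilon>0$ there are $\eta,C>0$, depending only on $\varepsilon,n,m,\kappa$, with the following property. Suppose that in $B(Q,2r)$ the domain $\Omega$ is the region above a graph with Lipschitz constant at most $\eta$. Then every nontrivial solution in $B(Q,2r)$ satisfies*

$$D(Q,r/2)\le(1+\varepsilon)D(Q,r)+C. \tag{1.5}$$

From it we deduce answers to both questions.

**Main Theorem.** *Let $n\ge2$, and let $u$ be a nontrivial solution of (1.1) or (1.2) in $B$.*

*a) Suppose that $\partial\Omega$ is $C^1$, or more generally is locally a Lipschitz graph with constant at most $\eta_0(n,m,\kappa)$. Then $u$ vanishes to infinite order only on a subset of $B\cap\partial\Omega$ of surface measure zero. In the case of (1.2), $\frac{\partial u}{\partial N}-pN\neq0$ a.e. on $B\cap\partial\Omega$.*

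*b) Suppose that $\partial\Omega$ is $C^{1,\alpha}$ for some $\alpha\in(0,1)$. For each $\varepsilon>0$ there are $C,R_0>0$, independent of $u$, such that*

$$D(Q,r)\le C\{1+D(Q,R)\}^{1+\varepsilon} \tag{1.6}$$

*whenever $Q\in\partial\Omega$, $0<r<R<R_0$ and $B(Q,2R)\subset B$. In particular, $u$ does not vanish to infinite order at any point of $B\cap\partial\Omega$.*

Since $u=0$ on the boundary, $\frac{\partial u}{\partial N}-pN$ vanishes exactly where the physical traction does. On $C^{1,\alpha}$ domains this set has Hausdorff dimension at most $n-2$ (Corollary 3.11). We treat only constant coefficients. We do not know whether (1.6) holds with $\varepsilon=0$, or on general convex domains.

Our method has some resemblance to the work of Shen [S], which extends identities of Maz'ya [M]. With $\rho=|x-y|$, Shen integrates $\Delta^2u$ against

$$\rho^{-a}u\qquad\text{and}\qquad \rho^{1-a}\frac{\partial u}{\partial\rho}, \tag{1.7}$$

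so that the geometry enters only through the sign of $\langle x-y,N\rangle$ in a boundary integral. On convex domains the resulting form is nonnegative for $0<a\le n-2$, and this gives upper bounds for solutions. Lower bounds call for arbitrarily large powers, and for these the form is indefinite.

We too use a power weight, a radial multiplier and a sign condition, but apply them to one Laplacian at a time. We also add a power of the distance $d$ to the boundary. In place of the boundary integral we then get a solid integral with density of size $\langle x-y,\nabla d\rangle^2d^{-2}$, and the inequality

$$\tau\|\rho^{-\tau}d^{-j-1}w\|_2\le C\|\rho^{-\tau}d^{-j}\Delta w\|_2 \tag{1.8}$$

for $w$ supported outside a boundary layer of width comparable to $1/\tau$. This inequality can be iterated, and it bounds a solution by its values in the layer with no loss in $\tau$. Inside the layer, the Dirichlet condition and the inequality $\langle x-y,N\rangle>0$ give the reverse bound with a small constant. Together they prove Theorem 1.4.

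Several ideas are borrowed. Identity (2.7) is a form of the classical commutator computation for Carleman estimates, and the bounded correction of a logarithmic weight is as in [KSU]. The reflection formulas go back to Lorentz, Duffin [D] and Huber [H]. The passage from (1.5) to part (a) follows Tolsa [T] and uses the idea of Logunov's hyperplane lemma [Lo]; see also [LMNN]. In Section 3 we subtract Taylor polynomials from potentials, as Sawyer did in [Sa].

## 2. Doubling Estimates on Lipschitz Domains

This section contains the proofs of Theorem 1.4 and of part (a) of the Main Theorem. Both are local, so we take $\Omega=\{x_n>\psi(x')\}$ with $\psi(0)=0$ and $\|\nabla\psi\|_\infty\le\eta$, where $\eta$ is small. Let $\ell=m$ for (1.1) and $\ell=2$ for (1.2). In (1.2) the function $p$ is harmonic, so in all cases $\Delta^\ell u=0$ in $B\cap\Omega$. Constants may always depend on $n,m,\kappa$.

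Let $\psi_t$ be the standard mollification of $\psi$ at scale $t$. The map

$$\Lambda(x',t)=(x',t+\psi_t(x')) \tag{2.1}$$

satisfies $|\nabla\Lambda-I|\le C\eta$ and $|\nabla^k\Lambda|\le C_k\eta t^{1-k}$ for $k\ge2$. It is a diffeomorphism of $\mathbb R^n_+$ onto $\Omega$. Let $d$ be the last component of $\Lambda^{-1}$. It agrees with $x_n-\psi(x')$ and with $\operatorname{dist}(x,\partial\Omega)$ up to a factor of $2$, and

$$|\nabla d-e_n|\le C\eta,\qquad |\nabla^kd|\le C_k\eta\, d^{1-k}\quad(k\ge2). \tag{2.2}$$

We fix a smooth function $\chi:\mathbb R\to[0,1]$ that vanishes near $(-\infty,1]$ and equals $1$ on $[2,\infty)$. Solutions for $\Omega=\mathbb R^n_+$ will be called *flat*.

We first recall Caccioppoli's inequality and the regularity of flat solutions. Both are standard; see [ADN], [GM] and [S, Lemma 2.1].

**Lemma 2.3.** *If $Q\in\partial\Omega$ and $u$ is a solution in $B(Q,2r)$, then*

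$$\sum_{j\le m}r^j\|\nabla^ju\|_{L^2(B(Q,r))}\le C\,h(Q,2r). \tag{2.4}$$

*If $x_n\ge0$ and $u$ is a flat solution in $B(x,2r)$, then $u$ is smooth up to the boundary, and*

$$|\nabla^ju(x)|\le C_jr^{-j-n/2}\|u\|_{L^2(B(x,2r))}\qquad(j\ge0). \tag{2.5}$$

In the next identity $e^\Phi$ will be essentially $\rho^{-\tau}d^{-j}$, so that the multiplier $Av$ is radial to leading order.

**Lemma 2.6.** *Let $\Phi,g$ be smooth real functions on an open set, and let $w$ be smooth with compact support in it. Put $v=e^\Phi w$, $Sv=\Delta v+|\nabla\Phi|^2v$ and $Av=-2\nabla\Phi\cdot\nabla v-v\Delta\Phi$. Then*

$$\begin{aligned}\int e^{2\Phi}|\Delta w|^2={}&\int|Av|^2+\int|Sv+2gv|^2+4\int\langle(\nabla^2\Phi+gI)\nabla v,\nabla v\rangle\\&+\int\Big\{4\langle(\nabla^2\Phi-gI)\nabla\Phi,\nabla\Phi\rangle-\Delta^2\Phi-2\Delta g-4g^2\Big\}v^2.\end{aligned} \tag{2.7}$$

*Proof.* We have $e^\Phi\Delta w=Sv+Av$. Integration by parts gives

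$$2\int Sv\,Av=4\int\langle\nabla^2\Phi\nabla v,\nabla v\rangle+\int\{4\langle\nabla^2\Phi\nabla\Phi,\nabla\Phi\rangle-\Delta^2\Phi\}v^2,$$

$$\int gv\,Sv=-\int g|\nabla v|^2+\int\{g|\nabla\Phi|^2+\tfrac12\Delta g\}v^2.$$

Now use $|Sv|^2=|Sv+2gv|^2-4gv\,Sv-4g^2v^2$. ∎

For $0<\delta<1/16$ we place the pole inside $\Omega$, at $y=\delta e_n$. Put $\rho=|x-y|$ and $\omega=(x-y)/\rho$.

**Lemma 2.8.** *There are $\eta_1,C>0$ and $R\ge8$, depending on $\delta$, such that if $\eta\le\eta_1$, then (1.8) holds for $1\le j\le\ell$, all $\tau>0$, and all smooth $w$ with compact support in*
$$\{x\in\Omega:\ 1/4<\rho<2,\ \tau d>R\}.$$
*Consequently,*

$$\tau^\ell\|\rho^{-\tau}d^{-\ell-1}w\|_2\le C\|\rho^{-\tau}d^{-1}\Delta^\ell w\|_2. \tag{2.9}$$

*Proof.* With $C_2$ from (2.2) and a constant $K$ to be chosen, let

$$\Phi=-\tau\log\rho-j\log d+\tfrac12K\rho^2,\qquad g=\tau\rho^{-2}+C_2j\eta\,d^{-2}.$$

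Then

$$\nabla^2\Phi=\frac{\tau}{\rho^2}(2\omega\otimes\omega-I)+\frac{j}{d^2}\nabla d\otimes\nabla d-\frac jd\nabla^2d+KI,$$

so $\nabla^2\Phi+gI\ge0$. The component of $\nabla\Phi$ orthogonal to $\omega$ has length at most $C/d$. Hence

$$\langle(\nabla^2\Phi-gI)\nabla\Phi,\nabla\Phi\rangle\ge\frac{j}{d^2}\Big\{\langle\nabla d,\nabla\Phi\rangle^2-2C_2\eta|\nabla\Phi|^2\Big\}+K|\nabla\Phi|^2-\frac{C\tau}{d^2}. \tag{2.10}$$

Also $|\Delta^2\Phi|+2|\Delta g|+4g^2\le C(\tau^2+d^{-4})$. In both estimates $C$ is independent of $K$ and $\delta$.

On the support of $w$ we have $\tau\ge cR$ and $\nabla\Phi=-\tau\rho^{-1}(\omega+E)$, where $|E|\le C(1+K)/R$. Once $K$ is fixed we will take $R$ so large that $|E|\le\delta/100$. Then $\tau/4\le|\nabla\Phi|\le8\tau$.

Suppose $d\le\delta/4$. For small $\eta$ we have $x_n\le\delta/2$, and therefore $-\langle\omega,\nabla d\rangle\ge\delta/5$. The first term on the right of (2.10) is then at least $c\delta^2\tau^2d^{-2}$. If $d>\delta/4$, that term is at least $-C\eta\delta^{-2}\tau^2\ge-\tau^2$.

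Fix $K$ large enough to dominate the terms of size $\tau^2$. The coefficient of $v^2$ in the last integral of (2.7) is then everywhere at least

$$c\delta^2\tau^2d^{-2}-C(\tau d^{-2}+d^{-4})\ge(c\delta^2-C/R)\,\tau^2d^{-2}.$$

For large $R$ this proves (1.8), since $e^{K\rho^2/2}$ is bounded above and below. Applying (1.8) to $w,\Delta w,\dots,\Delta^{\ell-1}w$ with $j=\ell,\ell-1,\dots,1$ gives (2.9). ∎

The next two lemmas deal with the boundary layer. We write $z^*=(z',-z_n)$ for $z\in\mathbb R^n$.

**Lemma 2.11.** *Let $u$ be a flat solution in $B(0,r)$. Its restriction to $x_n>0$ has an extension $U$ that satisfies the same equation in all of $B(0,r)$. Moreover, with constant coefficients $A_\beta$,*

$$U(x^*)=\sum_{|\beta|\le2\ell-2}A_\beta\,x_n^{|\beta|}\partial^\beta u(x)\qquad(x_n>0). \tag{2.12}$$

*Proof.* For (1.1) this is Huber's reflection theorem [H], according to which

$$U(x^*)=\sum_{k=0}^{m-1}\frac{(-1)^{m+k}}{(k!)^2}\,x_n^{m+k}\Delta^k\big(x_n^{k-m}u\big).$$

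For (1.2), let $c=(1+2\kappa)^{-1}$ and

$$w=-u^*+c\{x_n^2\Delta u-2x_n\nabla u_n+2x_n(\operatorname{div}u)e_n\},$$
$$q=(2c-1)p-4c\,\partial_nu_n+2c\,x_n\partial_np.$$

Using (1.2) and $\Delta p=0$, one finds $\Delta w=\nabla q$ and $\operatorname{div}w+\kappa q=0$. On $x_n=0$ we have $w=0$, $\partial_nw=-\partial_nu^*$ and $q=p$. Extend $u$ and $p$ by giving them the values $w(x)^*$ and $q(x)$ at $x^*$. The extended pair is $C^1\times C^0$ across $x_n=0$ and solves the system on both sides. It therefore solves the system in the ball. ∎

**Lemma 2.13.** *Let $\Xi$ be a compact subset of $\{\xi\in\mathbb R^n:\xi_n>0\}$, and let $R',M,\sigma>0$. There is $L>R'$ such that, if $\eta\le1/L$, $\xi\in\Xi$ and $u$ is a solution in $B(0,L)$, then*

$$\int_{B(0,R')}e^{2\xi\cdot x}|u|^2\,dx\le\sigma\int_{B(0,L)}\frac{e^{2\xi\cdot x}|u|^2}{(1+|x|)^M}\,dx. \tag{2.14}$$

*Proof.* Otherwise there are counterexamples with $L\to\infty$, normalized so that the left side equals $1$. By (2.4) a subsequence converges weakly in $W^{m,2}_{loc}(\mathbb R^n)$ and strongly in $L^2_{loc}(\mathbb R^n)$. The limit is a flat solution $u\not\equiv0$ with
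$$\int e^{2\xi\cdot x}|u|^2(1+|x|)^{-M}dx<\infty$$
for some $\xi\in\Xi$. By (2.5) and (2.12), the function $V=e^{\xi'\cdot x'}U$ satisfies

$$|V(x)|\le C(1+|x|)^Ce^{-\xi_n|x_n|}\quad\text{in }\mathbb R^n.$$

Since $\Delta^\ell U=0$, the Fourier transform of the tempered distribution $V$ is supported on the sphere of radius $|\xi'|$. By the Paley–Wiener–Schwartz theorem, for each $x'$ the function $t\mapsto V(x',t)$ also has a compactly supported Fourier transform. That transform is real analytic, because $\xi_n>0$. Hence $V\equiv0$, a contradiction. ∎

**Proof of Theorem 1.4.** We may take $Q=0$ and $r=1$, and we write $h(s)=h(0,s)$. Fix $\delta$, let $R$ be as in Lemma 2.8, and let $\tau$ be large. Define the subsets of $\Omega$

$$G=\{\tfrac12-2\delta\le\rho\le2-3\delta\},$$
$$G'=\{\tfrac12-4\delta\le\rho\le\tfrac12-\delta\}\cup\{2-4\delta\le\rho\le2-\delta\},$$

and the quantities

$$X=\Big\|\frac{\rho^{-\tau}u}{(1+\tau d)^{\ell+1}}\Big\|_{L^2(G)},\qquad Y=\|\rho^{-\tau}u\|_{L^2(G\cap\{\tau d\le4R\})},\qquad Z=\|\rho^{-\tau}u\|_{L^2(G')}.$$

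Let $\zeta(\rho)$ be a cut-off equal to $1$ on $G$ and supported in $\frac12-3\delta<\rho<2-2\delta$. We apply (2.9) to the components of $w=\zeta\,\chi(\tau d/R)\,u$.

The function $\Delta^\ell w$ vanishes outside $\{R\le\tau d\le2R\}\cup\operatorname{supp}\nabla\zeta$. Interior estimates give

$$|\Delta^\ell w(x)|^2\le C\tau^{4\ell+n}\int_{B(x,1/\tau)}|u|^2.$$

On such a ball $\rho^{-\tau}$ varies by a bounded factor, and $d^{-1}\le\tau$ on the support of $w$. Thus the right side of (2.9) is at most $C\tau^{2\ell+1}(Y+Z)$. Since $w=u$ on $G\cap\{\tau d\ge2R\}$, we obtain

$$X\le C_*(Y+Z), \tag{2.15}$$

where $C_*$ depends on $\delta$, but not on $\tau$ or on $\eta\le\eta_1$.

To estimate $Y$, put $R'=10R$ and consider $P\in\partial\Omega$ with $\operatorname{dist}(P,G)\le R'/\tau$. Let
$$\xi=\frac{y-P}{|y-P|^2}.$$
Then $|\xi|\le4$ and, for small $\eta$, $\xi_n\ge\delta/8$. This is the sign condition $\langle P-y,N\rangle>0$. Let $L$ be given by Lemma 2.13 for these $\xi$, with $M=2\ell+2+n$ and a number $\sigma$ to be chosen. For $|x-P|\le L/\tau$,

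$$\rho(x)^{-\tau}=\rho(P)^{-\tau}\exp\{\tau\xi\cdot(x-P)+O(L^2/\tau)\}.$$

So if $\eta\le1/L$ and $\tau$ is large, (2.14) rescales to

$$\int_{B(P,R'/\tau)}\rho^{-2\tau}|u|^2\le2\sigma\int_{B(P,L/\tau)}\frac{\rho^{-2\tau}|u|^2}{(1+\tau|x-P|)^M}.$$

Multiply by $\tau^{n-1}$ and integrate in $P$ with respect to the surface measure $dS$. Each point of $G\cap\{\tau d\le4R\}$ lies in $B(P,R'/\tau)$ for a set of $P$ of measure at least $c\tau^{1-n}$. For large $\tau$ we also have $T(P,L/\tau)\subset G\cup G'$, and

$$\tau^{n-1}\int_{\partial\Omega}(1+\tau|x-P|)^{-M}dS(P)\le C(1+\tau d(x))^{-2\ell-2}.$$

Hence $Y^2\le C\sigma(X^2+Z^2)$, with $C$ independent of $L$. Choose $\sigma$ so that $C_*Y\le(X+Z)/2$. Then (2.15) gives $X\le CZ$ for all $\tau\ge\tau_0$.

It follows that

$$h(1)\le h(\tfrac12)+C\tau^{\ell+1}(1+\delta)^\tau\big\{(\tfrac12-4\delta)^{-\tau}h(\tfrac12)+(2-4\delta)^{-\tau}h(2)\big\}.$$

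Given $\varepsilon'\in(0,1)$, we may take $\delta$ so small that this implies

$$h(1)\le C2^{(1+\varepsilon')\tau}h(\tfrac12)+C2^{-(1-\varepsilon')\tau}h(2).$$

For $\tau=(1-\varepsilon')^{-1}D(0,1)+C'$ with $C'$ large, the last term is at most $h(1)/2$. Therefore $D(0,\frac12)\le\frac{1+\varepsilon'}{1-\varepsilon'}D(0,1)+C$, which is (1.5). ∎

To prove part (a), we show that a large doubling index decreases on average.

**Lemma 2.16.** *There are $C,\theta>0$ such that, if $u$ is a solution in $B(0,4)$ with $h(0,4)\le1$, and $0<s\le1/8$, then*

$$h(0,1)\le C\big(s^{-2\ell}\|u\|_{L^2(T(0,3)\cap\{d<4s\})}\big)^\theta.$$

*Proof.* Call the quantity in parentheses $\sigma$. We may assume $\sigma\le1$. Let $w=\chi(d/s)u$, extended by zero, and let $f=1_{B(0,2)}\Delta^\ell w$. Interior estimates give $\|f\|_2\le C\sigma$.

Let $\Gamma$ be the fundamental solution of $\Delta^\ell$. Then $\|\Gamma*f\|_{L^2(B(0,2))}\le C\sigma$, and $W=w-\Gamma*f$ is polyharmonic in $B(0,2)$. The $L^2$ norm of $W$ is at most $C$ on $B(0,2)$, and at most $C\sigma$ on $B(-e_n,1/2)$, where $w=0$. The interior three-ball inequality for polyharmonic functions, applied along a chain of balls, gives $\|W\|_{L^2(B(0,1))}\le C\sigma^\theta$ with $0<\theta<1$. Finally, $\|u-W\|_{L^2(B(0,1))}\le C\sigma$. ∎

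Fix an integer $a$ with $2^a\ge3\sqrt n$. For a cube $q\subset\mathbb R^{n-1}$, let $\hat q$ be the part of $\partial\Omega$ above $q$, and let $r(q)$ be $2^a$ times the side of $q$. Put
$$D(q)=\sup_{Q\in\hat q}D(Q,r(q)).$$

**Lemma 2.17.** *There are $\eta_0,C>0$ and an integer $k$ with the following property. Let $\eta\le\eta_0$, and let $u$ be a nontrivial solution in a ball containing $B(Q,2r(q))$ for all $Q\in\hat q$. Divide $q$ into $M=2^{k(n-1)}$ equal cubes $q'$. Then*

$$\frac1M\sum_{q'}D(q')\le\Big(1-\frac1{4M}\Big)D(q)+C. \tag{2.18}$$

*Proof.* Fix $k>8(a+4)/\theta$. By Theorem 1.4, if $\eta_0$ is small, then

$$D(Q,2^{-j}r)\le\Big(1+\frac1{4M}\Big)D(Q,r)+C \tag{2.19}$$

for $Q\in\hat q$, $r\le r(q)$ and $0\le j\le k$. It therefore suffices to show that, when $D=D(q)$ is large, at least one subcube has $D(q')\le D/2$.

Normalize so that $q$ has center $0$ and side $8$, and $h(0,2r(q))=1$. Suppose every $\hat q'$ contains a point $Q'$ with $D(Q',r(q'))>D/2$. For large $D$, (2.19) gives $D(Q',2^jr(q'))\ge D/4$ for $0\le j\le k$. Hence

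$$h(Q',r(q'))\le2^{-kD/4}h(Q',r(q))\le2^{-kD/4}.$$

The balls $B(Q',r(q'))$ cover $T(0,3)\cap\{d<4\cdot2^{-k}\}$. By Lemma 2.16,
$$h(0,1)\le C_k2^{-\theta kD/4}.$$
On the other hand, $2r(q)=2^{a+4}$, and (2.19) at the origin gives $h(0,1)\ge2^{-2(a+4)D}$. By the choice of $k$, these two bounds are incompatible for large $D$. ∎

We can now prove part (a).

**Theorem 2.20.** *Let $\eta\le\eta_0$, and let $u$ be a nontrivial solution in $B$. At a.e. point of $B\cap\partial\Omega$, $u$ does not vanish to infinite order. In the case of (1.2), $g=\frac{\partial u}{\partial N}-pN$ is nonzero a.e. on $B\cap\partial\Omega$.*

*Proof.* Take a small cube $q$ to which Lemma 2.17 applies, and put $r_j=2^{-j}r(q)$. Iteration of (2.18), together with (2.19), gives

$$\sup_j\int_{\hat q}D(Q,r_j)\,dS(Q)<\infty.$$

By Fatou's lemma, for a.e. $Q\in\hat q$,

$$\liminf_{j\to\infty}D(Q,r_j)<\infty,\qquad\liminf_{j\to\infty}\frac1j\sum_{i=1}^jD(Q,r_i)<\infty. \tag{2.21}$$

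The last sum equals $\log_2(h(Q,r_0)/h(Q,r_j))$. This proves the first assertion.

For (1.2) we use the solvability of the $L^2$ regularity problem on Lipschitz domains [DKV, FKV]; if $n=2$, add a dummy variable. Applied on $T(Q,s)$ and averaged over $s\in(3r/2,2r)$, it has the following standard local form. The functions $\nabla u$ and $p$ have nontangential limits a.e. and locally square integrable nontangential maximal functions, and for some constant $c_0$,

$$\int_{I(Q,r)}\big(|\nabla u|^2+|p-c_0|^2\big)\,dS\le\frac Cr\int_{T(Q,2r)}|\nabla u|^2\,dx. \tag{2.22}$$

Put $\mathcal M=-g\,dS$. Green's formula gives $\Delta u-\nabla(p1_\Omega)=\mathcal M$ in $B$. Since $\operatorname{div}u=-\kappa p1_\Omega$, it follows that

$$\Delta^2u=\Delta\mathcal M-(1+\kappa)^{-1}\nabla\operatorname{div}\mathcal M\quad\text{in }B. \tag{2.23}$$

Suppose $g=0$ on a set $E$ of positive measure. Then $p=0$ a.e. on $E$, because $\langle g,N\rangle=-(1+\kappa)p$. Choose a density point $Q$ of $E$ at which (2.21) holds. By (2.19) there are $s_i\to0$ with $h(Q,8s_i)\le Ch(Q,s_i)$.

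Rescale $B(Q,s_i)$ to the unit ball and normalize. We obtain solutions $(u_i,p_i)$ with $h(0,8)=1$ and $h(0,1)\ge c$. Since $p_i$ vanishes on at least half of $I(0,2)$, (2.22) and (2.4) show that $g_i$ is bounded in $L^2(I(0,2))$. It is supported on a set whose measure tends to zero, so $\|g_i\|_{L^1(I(0,2))}\to0$.

By (2.4), a subsequence of $u_i$ converges in $L^2(B(0,2))$ to a nonzero limit. By (2.23) this limit is biharmonic in $B(0,2)$. It vanishes on $B(-e_n,1/2)$, which contradicts analyticity. ∎

## 3. Doubling Estimates on $C^{1,\alpha}$ Domains

We turn to part (b) of the Main Theorem. By Theorem 1.4, $D(Q,r)$ grows more slowly than any power of $1/r$, while the boundary flattens at the rate $r^\alpha$. It is therefore enough to have a perturbation estimate whose constants are polynomial in the order of vanishing.

Let $B_s^+=B(0,s)\cap\mathbb R^n_+$. For $v\in W^{m,2}(B(0,s))$ vanishing in $x_n<0$, put
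$$Jv=(x_n^{j-m}\nabla^jv)_{0\le j\le m}.$$
By Hardy's inequality on vertical segments, the norms of $Jv$ and $\nabla^mv$ in $L^2(B_s^+)$ are comparable. For an integer $k\ge1$, define

$$H(v,s)=s^{-\gamma}\|Jv\|_{L^2(B_s^+)},\qquad\gamma=k+\frac{n+1}2. \tag{3.1}$$

The estimate we need is

$$\sup_{r\le s\le r_0}H(v,s)\le C_0k^b\{H(v,r)+H(v,r_0)\}, \tag{3.2}$$

with $C_0$ and $b$ independent of $k$, $r$ and $r_0$. We prove it first for flat solutions, and then for small perturbations of them.

By Lemma 2.11, a flat solution $U$ has a Taylor expansion at $0$, and each homogeneous term is again a flat solution. Let $\Pi U$ be the Taylor polynomial of degree $k+m$.

**Lemma 3.3.** *There are $C,b>0$ such that every flat solution $U$ in $B(0,t)$ satisfies*

$$\begin{aligned}H(\Pi U,s)&\le Ck^b(t/s)^{1/2}H(U,t)&&(s\ge t),\\H(U-\Pi U,s)&\le Ck^b(s/t)^{1/2}H(U,t)&&(s\le t).\end{aligned} \tag{3.4}$$

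*In particular, (3.2) holds for flat solutions in $B(0,r_0)$.*

*Proof.* We may assume $t=1$ and $H(U,1)=1$. Extend $U$ by Lemma 2.11, and put $W=\nabla^mU$. By (2.5) and (2.12),
$$|W(x)|\le C(1-|x|)^{-b_1}$$
in the unit ball, for some fixed $b_1$.

Since $\Delta^\ell W=0$, Almansi's expansion shows that the projection of $W(s\,\cdot)$ onto the spherical harmonics of degree $\nu$ has the form
$$s^\nu\sum_{i=0}^{\ell-1}s^{2i}Y_{\nu,i}.$$
When $\frac1{2(\nu+2)}\le1-s\le\frac1{\nu+2}$, we have $s^\nu\ge c$. For these $s$ the sum has norm at most $C(\nu+1)^{b_1}$ in $L^2(S^{n-1})$. Lagrange interpolation in $s^2$, at $\ell$ equally spaced points of this range, gives
$$\|Y_{\nu,i}\|_{L^2(S^{n-1})}\le C(\nu+1)^{b_2},\qquad b_2=b_1+\ell-1.$$

Let $P_j$ be the Taylor term of $U$ of degree $j+m$. Then $\nabla^mP_j=|x|^j\sum_{\nu+2i=j}Y_{\nu,i}$, so

$$H(P_j,s)\le C(j+1)^{b_2}s^{j-k-1/2}.$$

Put $b=b_2+1$. Summation over $j\le k$ gives the first inequality in (3.4). Summation over $j>k$ gives the second for $s\le1-\frac1{k+1}$. For the remaining $s\le1$ we have $s^{-\gamma}\le C$, and we estimate $U$ and $\Pi U$ separately by their norms on $B_1^+$.

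To obtain (3.2), use the first inequality with $t=r$ and the second with $t=r_0$. ∎

Let $\mathfrak a(v,\varphi)=\int\nabla^mv\cdot\nabla^m\varphi$, with the term $\kappa^{-1}\int\operatorname{div}v\operatorname{div}\varphi$ added in the Lamé case. Test functions belong to $C_0^\infty(\mathbb R^n_+)$, and in the Stokes case they are divergence free. For $F\in L^2(\mathbb R^n_+)$, the Lax–Milgram theorem gives an element $\mathcal GF$ of the completion of the test functions in the norm $\|\nabla^m\cdot\|_2$ such that

$$\mathfrak a(\mathcal GF,\varphi)=\int F\cdot J\varphi\ \text{ for all test functions }\varphi,\qquad\|J\mathcal GF\|_2\le C\|F\|_2. \tag{3.5}$$

**Lemma 3.6.** *Let $v\in W^{m,2}(B(0,r_0))$ vanish for $x_n<0$, and in the Stokes case let $\operatorname{div}v=0$. Suppose that, for all test functions supported in $B_{r_0}^+$,*

$$\mathfrak a(v,\varphi)=\int F\cdot J\varphi,\qquad\text{where }|F|\le\sigma|Jv|. \tag{3.7}$$

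*There are constants $c,C_0>0$ such that, if $\sigma\le ck^{-2b-1}$, then (3.2) holds for all $0<r<r_0$.*

*Proof.* Denote the left side of (3.2) by $S$. Extend $F$ by zero outside $B_{r_0}^+$. Put $t_i=r(1+1/k)^i$. For the finitely many $i\ge0$ with $t_i<r_0$, let
$$F_i=F1_{\{t_i\le|x|<t_{i+1}\}}.$$
Since $(1+1/k)^\gamma\le C$, we have $\|F_i\|_2\le C\sigma t_i^\gamma S$.

The function $g_i=\mathcal GF_i$ is a flat solution in $B(0,t_i)$. By (3.5), $H(g_i,s)\le C\sigma S(t_i/s)^\gamma$ for $s\ge t_i$. Lemma 3.3 now gives, for all $s>0$,

$$H(g_i-\Pi g_i,s)\le Ck^b\sigma S\,\min(s/t_i,\ t_i/s)^{1/2}.$$

The sum of the last factor over $i$ is at most $Ck$. For $s\ge r$ we also have $H(\mathcal G(F1_{B_r^+}),s)\le C\sigma S$. Thus

$$E=\mathcal G(F1_{B_r^+})+\sum_i(g_i-\Pi g_i)$$

satisfies $H(E,s)\le Ck^{b+1}\sigma S$ for $r\le s\le r_0$.

Each $\Pi g_i$ is a flat solution. Hence $v-E$ is a flat solution in $B(0,r_0)$, and Lemma 3.3 applies to it. We obtain

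$$S\le Ck^b\{H(v,r)+H(v,r_0)\}+Ck^{2b+1}\sigma S.$$

Since $S$ is finite, the last term can be absorbed when $c$ is small. ∎

Part (b) follows by combining Lemma 3.6 at small scales with Theorem 1.4 at the remaining scales.

**Theorem 3.8.** *Let $\Omega$ be a bounded $C^{1,\alpha}$ domain, and let $\varepsilon>0$. There are $C,R_0>0$ such that (1.6) holds whenever $Q\in\partial\Omega$, $0<r<R<R_0$ and $u$ is a nontrivial solution in $B(Q,2R)$.*

*Proof.* Put $\beta=\varepsilon/(1+\varepsilon)$ and $\varepsilon_1=\alpha\beta/(4b+2)$. After a rigid motion and a dilation we have $Q=0$ and $R=1$, and in $B(0,2)$ the domain is given by $x_n>\psi(x')$, where

$$\psi(0)=0,\qquad\nabla\psi(0)=0,\qquad\|\nabla\psi\|_{C^\alpha(\mathbb R^{n-1})}\le CR_0^\alpha.$$

Take $R_0$ so small that the last bound is at most $1$ and Theorem 1.4 applies with $\varepsilon_1$. Write $h(s)=h(0,s)$ and $D_0=1+D(0,1)$. Iteration of (1.5) gives

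$$D(0,s)\le Cs^{-2\varepsilon_1}D_0\qquad(0<s\le1). \tag{3.9}$$

Here a nondyadic radius is handled by adding the indices at the two neighboring dyadic radii.

We flatten the boundary with the map (2.1). It now satisfies

$$|\nabla\Lambda-I|+\sum_{j=2}^{m+1}x_n^{j-1}|\nabla^j\Lambda|\le C|x|^\alpha.$$

Set $v=u\circ\Lambda$. In the Stokes case use instead the Piola transform
$$v=(\det\nabla\Lambda)(\nabla\Lambda)^{-1}\,u\circ\Lambda,$$
which is divergence free. In either case the chain rule gives
$$(\nabla^mu)\circ\Lambda=\nabla^mv+\mathcal B(x)Jv,\qquad|\mathcal B(x)|\le C|x|^\alpha.$$
Test functions transform in the same way. Changing variables in the weak form of the equation, we find that (3.7) holds for every $r_0\le1/8$, with $\sigma=Cr_0^\alpha$. Moreover, Hardy's inequality and (2.4) give

$$c\,h(s/2)\le s^m\|Jv\|_{L^2(B_s^+)}\le C\,h(8s)\qquad(s\le1/8). \tag{3.10}$$

Given $k$, let $r_0=c_1k^{-(2b+1)/\alpha}$, with $c_1$ so small that Lemma 3.6 applies. By (3.9),
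$$D(0,s)\le Ck^\beta D_0\qquad(r_0/4\le s\le1).$$
Together with (3.10), this yields

$$\frac{H(v,r_0/2)}{H(v,r_0)}\ge c\,2^k\,\frac{h(r_0/4)}{h(8r_0)}\ge2^{\,k-Ck^\beta D_0}.$$

Choose $k=\lceil KD_0^{1+\varepsilon}\rceil$, so that $k^\beta D_0\le K^{\beta-1}k$. For a large constant $K$, the last ratio is at least $2^{k/2}\ge2C_0k^b$.

When $r\le r_0/2$, the term containing $H(v,r_0)$ in (3.2) is therefore at most half of the left side. Hence

$$H(v,2r)\le2C_0k^bH(v,r)\qquad(0<r\le r_0/2).$$

Using this five times, together with (3.10), we get $D(0,r)\le Ck$ for $r\le r_0/4$. For $r_0/4\le r\le1$ we already have $D(0,r)\le Ck^\beta D_0\le Ck$. This proves (1.6).

In particular $h(r)\ge(r/2)^{Ck}h(1)$ for $r\le1$, so $u$ does not vanish to infinite order at $Q$. ∎

**Corollary 3.11.** *Let $\Omega$ be $C^{1,\alpha}$, and let $u$ be a nontrivial solution of (1.2) in $B$. The zero set of $\frac{\partial u}{\partial N}-pN$ in $B\cap\partial\Omega$ has Hausdorff dimension at most $n-2$.*

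*Proof.* By the Schauder estimates (see [GM]), $\nabla u$ and $p$ are $C^\alpha$ up to the boundary. Their local $C^\alpha$ norms, with $p$ taken modulo constants, are controlled by the $L^2$ norm of $u$ on a larger ball.

Let $Z$ be a compact part of the zero set, and let $s>n-2$. We claim that for all $Q\in Z$ and all sufficiently small $r$, uniformly in $Q$, the set $Z\cap\overline{B(Q,r)}$ is covered by finitely many balls centered on $Z$ whose radii satisfy $\sum r_i^s\le r^s/2$. Iteration of the claim gives $\mathcal H^s(Z)=0$.

Suppose the claim fails along a sequence of balls with radii tending to zero. Rescale them to the unit ball, rotate, and normalize so that $h(0,4)=1$. The pressures vanish at the origin. By the Schauder estimates and Theorem 3.8, a subsequence converges to a nonzero flat solution, and the conormal derivatives converge uniformly in graph coordinates over $|x'|\le2$.

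The conormal derivative of the limit is real analytic by Lemma 2.11. It is not identically zero, by (2.23). Its zero set in $|x'|\le1$ thus has $\mathcal H^s$ measure zero, and is covered by finitely many open balls with $\sum(2r_i)^s\le1/2$. These balls eventually cover the rescaled zero sets in the closed unit ball. Doubling the radii allows us to center them on those sets, a contradiction. ∎
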